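# The transition to Bateman's formula for Euler's function in almost all short intervals

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $N(x,H)$ be the number of integers $m$ with $x<\varphi(m)\le x+H$. In long intervals $N(x,H)\sim cH$, where $c=\zeta(2)\zeta(3)/\zeta(6)$. We determine how large $H$ must be for this to hold for almost all $x\in[X,2X]$, and what happens when it is smaller. Put $L=\log\log X$ and write
$$\log H=\tfrac12L^2\log L-\tfrac34L^2+\tfrac{\tau}{\sqrt3}L^{3/2}\log L .$$
We prove that $N(x,H)=(\Phi(\tau)+o(1))\,cH$ for almost all $x$, uniformly for $1\le H\le X$, where $\Phi$ is the Gaussian distribution function. Thus the long-interval formula holds in almost all intervals if and only if $\tau\to+\infty$. The result is unconditional.

*2020 Mathematics Subject Classification.* 11N37, 11N60, 11N64.

*Key words.* Euler's function, short intervals, shifted primes, Dirichlet polynomials.

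## 1. Introduction

When the mean of an arithmetic function is carried by rare large values, it says little about what one finds in a typical place. A short interval misses the rare values, while a long one sees them all. A basic problem is to locate the length at which the mean becomes visible.

For bounded real multiplicative functions, Matomäki and Radziwiłł [14] showed that any length tending to infinity suffices. Mangerel [13] extended their theorem to divisor-bounded functions and intervals of polylogarithmic length. For the $k$-fold divisor function, Sun [16] found the critical length $(\log X)^{k\log k-k+1}$ and a Gaussian profile around it.

In this paper we solve the problem for the number of preimages of an integer under Euler's function. This number is not multiplicative, and it vanishes for almost all integers. Nevertheless it has a positive mean: by work of Erdős [5], Dressler [4] and Bateman [3],
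$$\#\{m:\varphi(m)\le Y\}\sim cY,\qquad c=\frac{\zeta(2)\zeta(3)}{\zeta(6)}=\prod_p\Big(1+\frac1{p(p-1)}\Big).\tag{1.1}$$
Balazard and Tenenbaum [2] improved Bateman's error term in (1.1). Their estimate gives
$$N(x,H):=\#\{m:x<\varphi(m)\le x+H\}\sim cH\tag{1.2}$$
for $x\exp\big(-c_0(\log x)^{3/5}(\log\log x)^{-1/5}\big)\le H\le x$, with some $c_0>0$. We know of no published asymptotic formula in substantially shorter intervals, even for almost all $x$.

Ascott and Teräväinen [1] recently showed that every interval $[x,x+x^{1/2}(\log x)^C]$ with $x$ large contains values of $\varphi$. Their lower bound for the number of these values loses a power of $\log x$. An asymptotic formula in *every* interval of length $x^{\vartheta}$, $\vartheta<1$, is ruled out by the preprint [15], which produces integers $v$ with more than $v^{1-\varepsilon}$ preimages. Some intervals must therefore be excluded.

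Our main result, Theorem 1, describes $N(x,H)$ for almost all $x\in[X,2X]$ and every $H\le X$. In particular, (1.2) holds for almost all $x$ as soon as
$$H\ge(\log X)^{\frac12\log\log X\,\log\log\log X},$$
and the constant $\frac12$ cannot be lowered. With $\tau$ as in the abstract, there are three regimes.

| Regime | Length | $N(x,H)/cH$ for almost all $x$ |
|---|---|---|
| Sparse | $\tau\to-\infty$ | tends to $0$ |
| Critical | $\tau\to\tau_0\in\mathbb R$ | tends to $\Phi(\tau_0)$ |
| Averaged | $\tau\to+\infty$ | tends to $1$ |

**Table 1.** The number of preimages of a typical interval.

The mechanism is as follows. For a random $m\le X$, a large prime $q$ divides $\varphi(m)$ about $\log\log X-\log\log q$ times as often as it divides a random integer. Multiplying these factors gives a weight $\rho(v)$, which plays the role of the density of the law of $\varphi(m)$. Values with $\rho(v)$ much larger than $H$ are too rare to meet a typical interval of length $H$. We prove that the values with $\rho(v)$ much smaller than $H$ are equidistributed at scale $H$. A typical interval thus receives the proportion of integers $m$ with $\rho(\varphi(m))\le H$, and this proportion is given by the central limit theorem of Erdős and Pomerance [6].

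Several ingredients come from earlier work.

- The division of frequencies according to the size of a short prime polynomial is that of [14].
- Ascott and Teräväinen [1] adapted this division to shifted primes, using small primes $p$ for which $p-1$ has few prime factors and a pointwise bound for a long prime polynomial. We use both devices.
- Truncating at a level matched to the length of the interval is Sun's approach to the divisor function [16].
- Our count of the solutions of $\varphi(m)=\varphi(m')$ sieves on the largest prime factors, in the manner of Maier and Pomerance [12] and Ford [7].

The main difficulty is that we must retain almost all $m$, and their values are shared by very many other integers. Luca and Pollack [11] showed that the number of such integers usually lies between $K^{1/2-\varepsilon}$ and $K^{3/2+\varepsilon}$, where $K=\exp(L^2\log L)$. To resolve the critical window we need diagonal and off-diagonal estimates that lose only a factor $\exp(o(L^{3/2}\log L))$. They must also survive the extraction of two prime factors from $m$.

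Section 2 contains the statements and the classical estimates that we use. In Section 3 we introduce $\rho$ and study it on typical values of $\varphi$. The diagonal and off-diagonal estimates are proved in Section 4, and Theorem 1 in Section 5.

## 2. Notation and results

### 2.1. Notation

The letters $p,q$ denote primes. We write $P^+(n)$ for the largest prime factor of $n$, and $\omega(n)$, $\Omega(n)$ for its number of prime factors without and with multiplicity. Throughout, $X$ is large, $1\le H\le X$, and
$$L=\log\log X,\qquad \ell=\log L,\qquad \Delta=L^{3/2}\ell^{1/4},\qquad \Delta'=L^{3/2}\ell^{2/3}.$$
We define $\tau=\tau(X,H)$ by
$$\log H=\tfrac12L^2\ell-\tfrac34L^2+\tfrac{\tau}{\sqrt3}L^{3/2}\ell ,$$
and put $\Phi(\tau)=(2\pi)^{-1/2}\int_{-\infty}^\tau e^{-s^2/2}\,ds$. The symbol $o(1)$ refers to $X\to\infty$ and is uniform in $H$. "Almost all $x$" means all $x\in[X,2X]$ outside a set of measure $o(X)$.

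### 2.2. The transition

**Theorem 1.** *For every $\varepsilon>0$ there is $X_0$ such that, for all $X\ge X_0$ and $1\le H\le X$, the set of $x\in[X,2X]$ with*
$$\Big|\frac{N(x,H)}{cH}-\Phi(\tau)\Big|>\varepsilon$$
*has measure at most $\varepsilon X$.*

**Corollary 1.** *Let $H=H(X)\in[1,X]$.*

*(i) We have $N(x,H)\sim cH$ for almost all $x$ if and only if $\tau\to+\infty$. This is the case when $\log H\ge\frac12L^2\ell$.*

*(ii) We have $N(x,H)=o(H)$ for almost all $x$ if and only if $\tau\to-\infty$. This is the case when $\log H\le(\frac12-\varepsilon)L^2\ell$ with $\varepsilon>0$ fixed.*

The corollary follows because $0<\Phi<1$ on $\mathbb R$ and $L^{3/2}\ell=o(L^2)$.

### 2.3. Classical estimates

Besides (1.1), Mertens' estimates and the Bombieri–Vinogradov theorem, we use the following facts. The Brun–Titchmarsh inequality gives
$$\sum_{p\le z,\ p\equiv1\ (d)}\frac1p\ll\frac{\log\log z}{\varphi(d)}\qquad(d\ge1,\ z\ge16).\tag{2.1}$$
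The Turán–Kubilius inequality states that, for real numbers $g(p)$,
$$\frac1Y\sum_{m\le Y}\Big(\sum_{p\mid m}g(p)-\sum_{p\le Y}\frac{g(p)}p\Big)^2\ll\sum_{p\le Y}\frac{g(p)^2}p.\tag{2.2}$$
Erdős and Pomerance [6] proved that, as $Y\to\infty$,
$$\frac1Y\#\Big\{m\le Y:\Omega(\varphi(m))\le\tfrac12(\log\log Y)^2+\tfrac{s}{\sqrt3}(\log\log Y)^{3/2}\Big\}\to\Phi(s).\tag{2.3}$$
Since $\Phi$ is continuous, the convergence is uniform in $s$.

Finally, let $F(t)=\sum_{n\le M}f_nn^{-it}$, let $T\ge2$, and let $\mathcal S\subset[-T,T]$ be $1$-separated. By [10, Theorems 9.1, 9.4 and 9.6],
$$\int_{-T}^T|F|^2\ll(T+M)\sum|f_n|^2,\tag{2.4}$$
$$\sum_{t\in\mathcal S}|F(t)|^2\ll\min\Big\{(T+M)\log 2M,\ \big(M+|\mathcal S|\sqrt T\big)\log 2T\Big\}\sum|f_n|^2.\tag{2.5}$$

## 3. The anatomy of typical values

We first define the weight $\rho$. We then list the properties shared by almost all integers and compute the long averages needed later.

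### 3.1. The weight

Put $y_j=\exp(e^j)$ and $J=\lfloor L-L^{1/4}\rfloor$. A prime $q$ is *central* if $L^3<q\le y_J$, and *marginal* otherwise. Define a completely multiplicative function $r$ and a completely additive function $\Omega^*$ by
$$r(q)=\begin{cases}L-\log\log q,&q\text{ central},\\1,&q\text{ marginal},\end{cases}\qquad 
\Omega^*(q)=\begin{cases}r(q)^{-1/2},&q\text{ central},\\ \ell,&q\text{ marginal},\end{cases}$$
and set
$$\rho(v)=e^{-L^2/2}\,r(v).$$

Mertens' estimates and partial summation give the following bounds, with all sums over $q\le X^2$:
$$\sum_{q\text{ marginal}}\frac1q\ll L^{1/4},\quad \sum_q\frac{\Omega^*(q)}q\ll L^{1/2},\quad \sum_q\frac{\sqrt{r(q)}}q\ll L^{3/2},\quad \sum_q\frac{r(q)}q\le\frac{L^2}2+O(L).\tag{3.1}$$
Since $r(q)/q\le\frac12$ and $\sum_q r(q)^2/q^2\ll1$, comparison with Euler products gives
$$\sum_{v\le X^2}\frac{\rho(v)}v\le e^{\Delta},\qquad \sum_{v\le X^2}\frac{\sqrt{r(v)}}v\le e^{\Delta}.\tag{3.2}$$

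The *central part* of $v$ is its largest divisor composed of central primes. If $\Omega^*(v)\le\Delta$, then $v$ has at most $\Delta/\ell$ marginal prime factors, counted with multiplicity, and $\Omega(v)\le\sqrt L\,\Delta$. In this case
$$r(v)\le e^{L^{5/2}},\qquad \sum_{d\mid v}r(d)^{-1/2}\le e^{\Delta},\qquad\text{the central part of $v$ is at most }X^{1/10}.\tag{3.3}$$
The last assertion holds because $\log y_J\le e^{-L^{1/4}}\log X$.

### 3.2. Regular integers

The *level* of a prime $q$ is the least $j\ge1$ with $q\le y_j$. The *rank* of an odd prime $p$ is the level of $P^+(p-1)$. Write $m=m_0m_1$, where $m_1$ is the product of the odd primes that divide $m$ exactly once. Let $K_j(m)$ be the number of primes $p\mid m_1$ of rank at least $j$, and put
$$E_j(m)=K_j(m)-(L-j).$$
We call $m$ *regular* if $m\le X^2$ and the following conditions hold.

- **(R1)** $m_0\le L$ and $\omega(m)\le2L$.
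- **(R2)** $\Omega^*(\varphi(m))\le\Delta$.
- **(R3)** $\big|\log\rho(\varphi(m))-\ell\,\Omega(\varphi(m))+\frac34L^2\big|\le\Delta$.
- **(R4)** $\sum_{j=1}^JE_j(m)^2/(L-j)\le L\ell^{1/2}$.

By the Cauchy–Schwarz inequality, (R4) implies $\sum_{j\le J}|E_j(m)|\le\Delta$.

**Lemma 1.** *Uniformly for $X^{1/3}\le Y\le X^2$, all but $o(Y)$ of the integers $m\le Y$ are regular.*

*Proof.* Note that $\log\log Y=L+O(1)$. The possible values of $m_0$ have a convergent sum of reciprocals. Together with (2.2) for $g=1$, this shows that (R1) holds for all but $o(Y)$ integers. We restrict attention to these. For any completely additive $g$ with $0\le g(q)\le\ell$, we then have
$$g(\varphi(m))=\sum_{p\mid m}g(p-1)+O(\ell^2).\tag{3.4}$$

*Condition (R2).* By (2.1) and (3.1), the mean of $\sum_{p\mid m}\Omega^*(p-1)$ is $O(L^{3/2})=o(\Delta)$. Apply (3.4) and Markov's inequality.

*Condition (R3).* Let $\psi=\ell\,\Omega-\log r$. This function is completely additive, with $0\le\psi(q)\le\ell$ and $\sum_{q\le X^2}\psi(q)/q\ll L$. Condition (R3) says that $|\psi(\varphi(m))-L^2/4|\le\Delta$. Expanding the square and using (2.1), we get
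$$\sum_{p\le Y}\frac{\psi(p-1)^2}p\ll L\Big(\sum_{q\le Y}\frac{\psi(q)}q\Big)^2+L\sum_{q\le Y}\frac{\psi(q)^2}q\ll L^3=o(\Delta^2).$$
By (2.2) and (3.4), it therefore suffices to show that
$$\sum_{p\le Y}\frac{\psi(p-1)}p=\frac{L^2}4+O(\ell L^{5/4}).\tag{3.5}$$

Write $\psi(p-1)=\sum_{q^a\mid p-1}\psi(q)$. By (2.1) and (3.1), the terms with $q$ marginal or $a\ge2$ contribute $O(\ell L^{5/4})$. The terms with $a=1$ and $p\le q^3$ contribute $O(\ell L)$, since each $p$ admits at most two such $q$. For the rest, the Bombieri–Vinogradov theorem and partial summation give
$$\sum_{q\text{ central}}\Big|\sum_{q^3<p\le Y,\ p\equiv1\ (q)}\frac1p-\frac{\log\log Y-\log\log q^3}{q-1}\Big|\ll L.$$
Up to an error $O(\ell L^{5/4})$, the left side of (3.5) thus equals $\sum_{q\text{ central}}\psi(q)r(q)/q$. With the same error, this is $\int_0^Lu\log(L/u)\,du=L^2/4$.

*Condition (R4).* We claim that, for $1\le j\le J$,
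$$\sum_{p\le Y,\ \text{rank}\ \ge j}\frac1p=L-j+O(\ell).\tag{3.6}$$
This is clear for $j=1$. For $j\ge2$, primes of rank at least $j$ exceed $y_{j-1}$, which gives the upper bound. For the lower bound, the primes in $(y_{j-1},y_j^{2L}]$ have reciprocal sum $O(\ell)$. By Rankin's trick, the larger primes of rank less than $j$ have reciprocal sum at most
$$\sum_{d\ge y_j^L,\ P^+(d)\le y_j}\frac1d\le e^{-L}\prod_{q\le y_j}\big(1-q^{-1+1/\log y_j}\big)^{-1}\ll e^{-L}\log y_j\le1 .$$
This proves (3.6).

Now $\omega(m_0)\ll\ell$ and $L-j\ge L^{1/4}$. So (2.2) and (3.6) show that $E_j(m)^2$ has mean $O(L-j)$. The sum in (R4) has mean $O(L)$, and Markov's inequality completes the proof. ∎

### 3.3. Long averages

The next lemma passes from counting by $m$ to counting by $\varphi(m)$.

**Lemma 2.** *Let $Y\to\infty$, and let $\mathcal A\subset\mathbb N$ and $\xi\in[0,1]$ depend on $Y$. Suppose that, for every fixed $d\in\mathbb N$ and $s>0$, the set $\mathcal A$ contains $(\xi+o(1))sY/d$ multiples of $d$ up to $sY$. Then*
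$$\#\{m\in\mathcal A:\varphi(m)\le Y\}=(c\xi+o(1))Y.$$

*Proof.* Fix $z$ and put $f(m)=\prod_{p\mid m,\,p\le z}p/(p-1)$. If $m\le Yf(m)$, then $\varphi(m)\le Y$. By inclusion–exclusion, the number of $m\in\mathcal A$ with $m\le Yf(m)$ is $(c_z\xi+o(1))Y$, where $c_z$ is the product in (1.1) restricted to $p\le z$. Letting $z\to\infty$ gives the lower bound. The same argument for the complement of $\mathcal A$, combined with (1.1), gives the upper bound. ∎

**Lemma 3.** *Uniformly for $X^{1/2}\le Y\le X^{3/2}$ and $|u|\le\Delta'$,*
$$\#\{m:\varphi(m)\le Y,\ \rho(\varphi(m))\le He^u\}=(c\,\Phi(\tau)+o(1))Y.$$
*Moreover, only $o(Y)$ of the integers with $\varphi(m)\le Y$ are not regular.*

*Proof.* Let $\mathcal A=\{m:\rho(\varphi(m))\le He^u\}$. For regular $m$, condition (R3) shows that membership of $\mathcal A$ amounts to
$$\Omega(\varphi(m))\le\tfrac12L^2+\big(\tau/\sqrt3+o(1)\big)L^{3/2}.$$
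By (2.3) and Lemma 1, $\mathcal A$ has $(\Phi(\tau)+o(1))Z$ elements up to $Z$, for $X^{1/3}\le Z\le X^2$.

For fixed $d$, the ratio $\varphi(dn)/\varphi(n)$ is an integer at most $d$. Its prime factors are marginal when $X$ is large, so $dn\in\mathcal A$ if and only if $n\in\mathcal A$. Lemma 2 now gives the first assertion. The second follows from Lemma 1 and Lemma 2 with $\xi=0$. ∎

## 4. Multiplicity and correlation estimates

Let $A(v)$ be the number of regular $m$ with $\varphi(m)=v$. We show that $A$ is essentially dominated by $\rho$. We then deduce the two estimates that control the mean squares in Section 5.

### 4.1. A weighted second moment

We need the following consequence of the upper bound sieve. Let $\nu\in\{1,2\}$, and let $B_1,\dots,B_\nu\le X^2$ be distinct positive integers. Then, for every $j\ge1$,
$$\sum_{\substack{q\text{ of level }j\\ B_iq+1\text{ prime for all }i\le\nu}}\frac1q\le L^4e^{-\nu j}.\tag{4.1}$$
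Indeed, let $E=B_1$ if $\nu=1$, and $E=B_1B_2|B_1-B_2|$ if $\nu=2$. By [9, Theorem 2.3], the number of $q\le z$ satisfying the primality conditions is $O\big((E/\varphi(E))^{\nu+1}z/(\log z)^{\nu+1}\big)$, with an absolute constant. Since $E/\varphi(E)\ll L$, partial summation gives (4.1).

**Proposition 1.** *There is an absolute constant $C$ such that*
$$\sum_v\frac{A(v)^2}{v\,\rho(v)}\le e^{C\Delta}.$$

*Proof.* Let $w$ be completely multiplicative, with $w(q)=1/r(q)$ for central $q$ and $w(q)=L^{-2}$ for marginal $q$. By (R2), $1/r(v)\le e^{2\Delta}w(v)$ whenever $A(v)>0$. It is therefore enough to prove that
$$\sum_{\substack{m,m'\text{ regular}\\ \varphi(m)=\varphi(m')}}\frac{w(\varphi(m))}{\varphi(m)}\le e^{-L^2/2+O(\Delta)}.\tag{4.2}$$

*Step 1: fixing the ranks.* Let $g=(m_1,m_1')$, and write
$$m_1=g\,p_1\cdots p_k,\qquad m_1'=g\,p_1'\cdots p'_{k'},\qquad g=p_1''\cdots p''_{k''},$$
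with each list increasing. No $p_i$ equals any $p'_{i'}$, and
$$v:=\varphi(m_0)\prod_i(p_i-1)=\varphi(m_0')\prod_{i'}(p'_{i'}-1).$$
We fix $m_0,m_0',k,k',k''$ and the ranks of all these primes. By (R1) there are $e^{O(L\ell)}$ choices, and we consider only those that arise from a regular pair.

Let $\kappa_j,\kappa_j',\kappa_j''$ count the primes of rank at least $j$ in the three lists. Then
$$K_j(m)=\kappa_j+\kappa_j'',\qquad K_j(m')=\kappa'_j+\kappa_j''.$$
The summand in (4.2) is $w(\varphi(g))/\varphi(g)$ times $w(v)/v$. We sum the two factors separately.

*Step 2: the common primes.* We have $\sum_{q\le X^2}w(q)/q\ll\ell$, and hence $\sum_{B\le X^2}w(B)/B\le L^{O(1)}$. Write $p-1=Bq$ with $q=P^+(p-1)$. By (4.1), the sum of $w(p-1)/(p-1)$ over $p\le X^2$ of rank $j$ is at most $L^{O(1)}e^{-j}$. The sum over $g$ is therefore at most
$$\exp\Big(O(L\ell)-\sum_{j\ge1}\kappa_j''\Big).\tag{4.3}$$

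*Step 3: the remaining primes.* List the prime factors of $v$, with multiplicity, in non-increasing order. Assign to each a row $i\in\{0,\dots,k\}$, so that the products along the rows are $\varphi(m_0),p_1-1,\dots,p_k-1$. Assign to each a column $i'\in\{0,\dots,k'\}$ in the same way, using the second factorization of $v$.

Call a factor *leading* if it is the first in a row $i\ge1$ or in a column $i'\ge1$. Let $q_1,\dots,q_s$ be the leading factors in order, so that $s\le4L$. Fix $s$ and the row, column and level of each $q_a$. There are $e^{O(L\ell)}$ choices. Let $n_{ii'}$ be the product of the non-leading factors in row $i$ and column $i'$. The $n_{ii'}$ and the $q_a$ determine all the $p_i$ and $p'_{i'}$, and
$$\frac{w(v)}v\le\prod_{i,i'}\frac{w(n_{ii'})}{n_{ii'}}\prod_{a\le s}\frac1{q_a}.$$

Suppose that $q_a$ is first in row $i\ge1$. Then $p_i=Bq_a+1$, where $B\le X^2$ is determined by the array $(n_{ii'})$ and by $q_{a+1},\dots,q_s$. The same holds for a column. If $q_a$ is first in both its row and its column, the two multipliers are distinct, since $p_i\ne p'_{i'}$.

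Keeping the array fixed, we can thus apply (4.1) to $q_1$, then to $q_2$, and so on. Each row or column other than the zeroth contributes $e^{-j}$, where $j$ is the rank of its prime. The sum over $q_1,\dots,q_s$ is at most
$$\exp\Big(O(L\ell)-\sum_{j\ge1}(\kappa_j+\kappa_j')\Big).\tag{4.4}$$

We bound the sum over the array by an Euler product. A marginal prime can occur in at most $(2L+1)^2$ entries. By (3.1), the marginal primes contribute a factor $e^{O(L^{1/4})}$.

A central prime $q$ of level $j$ does not divide $\varphi(m_0)\varphi(m_0')$. It can therefore occur in at most $\kappa_j\kappa_j'$ prescribed entries, and it satisfies $w(q)\le1/(L-j)$. The sum of $1/(q-1)$ over the primes of level $j$ is $1+O(e^{-j})$. Hence the sum over the array is at most
$$\exp\Big(\sum_{j\le J}\frac{\kappa_j\kappa_j'}{L-j}+O(L)\Big).\tag{4.5}$$

*Step 4: conclusion.* Put $E_j=E_j(m)$ and $E_j'=E_j(m')$. Since $\kappa_j\le L-j+|E_j|$ and $\kappa'_j\le L-j+|E'_j|$,
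$$\frac{\kappa_j\kappa_j'}{L-j}\le\kappa_j+|E_j'|+\frac{|E_jE_j'|}{L-j}.$$
By (R4), the exponent in (4.5) is at most $\sum_{j\le J}\kappa_j+O(\Delta)$. The product of (4.3), (4.4) and (4.5) is then at most
$$\exp\Big(O(\Delta)-\sum_{j\le J}K_j(m')\Big)=e^{-L^2/2+O(\Delta)}.$$
Summing over the $e^{O(L\ell)}$ fixed choices proves (4.2). ∎

### 4.2. The truncated multiplicities

Put $C_1=C+1$ and $R=He^{-\Delta'}$, and define
$$a(v)=\begin{cases}A(v),&\text{if }A(v)\le e^{C_1\Delta}\rho(v)\text{ and }\rho(v)\le R,\\0,&\text{otherwise.}\end{cases}$$
By Proposition 1, the $v\le Y$ with $A(v)>e^{C_1\Delta}\rho(v)$ contribute at most $Ye^{-\Delta}$ to $\sum A(v)$. Lemma 3 therefore gives
$$\sum_{v\le Y}a(v)=(c\,\Phi(\tau)+o(1))Y\qquad(X^{1/2}\le Y\le X^{3/2}).\tag{4.6}$$
By (R2), the bounds (3.3) hold whenever $a(v)>0$.

### 4.3. Correlations after inserting a prime

Let $P,Q$ be powers of two with $P\le\exp(L^{3/2}\ell^{1/2})$ and $2Q\le X^{1/5}$. Put $V=X/P$ and $U=V/Q$, so that $U\ge X^{3/4}$. Define
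$$b(v)=\sum_{\substack{(q-1)u=v\\ Q<q\le2Q,\ U/4<u\le4U}}a(u).$$
This function is supported in $(V/4,8V)$.

**Proposition 2.** *For every $h>0$,*
$$\sum_vb(v)^2\le e^{O(\Delta)}RV,\qquad \sum_{0<|v-v'|\le h}b(v)b(v')\le e^{O(\Delta)}hV.$$

*Proof.* Let $\tilde r(v)=\sum_{d\mid v}\sqrt{r(d)}$, so that $\tilde r(vv')\le\tilde r(v)\tilde r(v')$. Since $a(u)\le e^{C_1\Delta}\sqrt{R\rho(u)}$ for every $u$,
$$b(v)\le e^{C_1\Delta}\sqrt R\,e^{-L^2/4}\,\tilde r(v).$$
If $a(u)>0$, then (3.3) gives $e^{-L^2/4}\tilde r(u)\le e^\Delta\sqrt{\rho(u)}\le e^\Delta\sqrt R$. For such $u$ we have $b((q-1)u)\le e^{O(\Delta)}R\,\tilde r(q-1)$. Hence, by (4.6) and (3.2),
$$\sum_vb(v)^2=\sum_{q,u}a(u)\,b((q-1)u)\le e^{O(\Delta)}R\sum_{u\le4U}a(u)\sum_{d\le2Q}\tilde r(d)\le e^{O(\Delta)}RUQ .$$
This is the first estimate.

For the second, note that $\rho(u)=\rho(d)$, where $d$ is the central part of $u$. By (3.3),
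$$b(v)\le e^{C_1\Delta}\sum_{Q<q\le2Q}\ \sum_{d\le X^{1/10}}\rho(d)\,\mathbf 1_{(q-1)d\mid v}.$$
Let $f=(q-1)d$ and $f'=(q'-1)d'$ be two of these moduli, so that $ff'\le X^{3/5}\le V$. We count the pairs with $f\mid v$, $f'\mid v'$, $v\le8V$ and $0<|v-v'|\le h$.

The difference $v-v'$ is a non-zero multiple of $(f,f')$, so it takes at most $2h/(f,f')$ values. For each of them, $v$ lies in one class modulo $[f,f']$. There are thus $O(hV/ff')$ pairs. Summing over $q,q',d,d'$ and using (3.2) completes the proof. ∎

## 5. The short interval asymptotics

We prove the lower bound in Theorem 1 by extracting a small prime and a large prime from $m$, and then replacing the large prime by a continuous variable. The upper bound will follow from the lower bound and a count of total mass.

### 5.1. Shifted primes

Put
$$\beta(t)=\sum_{Q<q\le2Q}(q-1)^{-1-it},\qquad \beta^0(t)=\int_Q^{2Q}y^{-1-it}\frac{dy}{\log y}.$$
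The following is a variant, with a main term, of [1, Proposition 2.1]; see also [2]. We include a proof along the same lines.

**Lemma 4.** *Fix $\eta>0$. If $X$ is large enough, $X^\eta\le Q\le X$ and $|t|\le X$, then*
$$|\beta(t)-\beta^0(t)|\le\exp\big(-(\log X)^{1/6}\big).$$

*Proof.* Constants in this proof may depend on $\eta$. Let $Z=\exp((\log X)^{1/5})$. By partial summation it suffices to show that, for $Q\le Q'\le2Q$,
$$\sum_{Q<n\le Q'}\Lambda(n)(n-1)^{-it}=\int_Q^{Q'}y^{-it}\,dy+O(QZ^{-1/3}).\tag{5.1}$$

Suppose first that $|t|\le QZ$. The Vinogradov–Korobov zero-free region gives
$$\sum_{n\le y}\Lambda(n)n^{-it}=\frac{y^{1-it}}{1-it}+O\big(y\exp(-(\log y)^{1/4})\big)\qquad(|t|\le y^2).$$
The factor $(1-1/y)^{-it}$ has total variation $O(Z)$ on $[Q,2Q]$. So (5.1) follows by partial summation.

Now suppose that $|t|>QZ$. The integral in (5.1) is then $O(1)$. We use van der Corput's estimate [8, Theorem 2.9] in the following form. Suppose that $|f^{(j)}|\asymp_jFM^{-j}$ on $[M,2M]$ for every $j\ge1$, and that $F\le M^{D}$. Then, for every interval $I\subset(M,2M]$ and some $\delta=\delta(D)>0$,
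$$\sum_{n\in I}e^{if(n)}\ll M/F+M^{1-\delta}.\tag{5.2}$$

Apply Vaughan's identity with both parameters equal to $Q^{1/3}$. In the type I sums, the smooth variable $n$ has size $M\gg Q^{1/3}$ and the phase is $-t\log(dn-1)$. Here (5.2) applies with $F=|t|$ and saves a power of $Q$.

In the type II sums we have $d\asymp M'$ and $n\asymp M$, where $M,M'\gg Q^{1/3}$ and $MM'\asymp Q$. The coefficient of $d$ is $O(\log Q)$, and that of $n$ is bounded by the divisor function. After Cauchy–Schwarz in $n$, the phases are
$$t\big(\log(dn-1)-\log(d'n-1)\big).$$
For $d\ne d'$ they satisfy the hypothesis of (5.2) with
$$F\asymp\frac{|t|\,|d-d'|}{M'^2M}\gg \frac{Z|d-d'|}{M'}.$$
The square of a type II sum is therefore
$$\ll(\log Q)^{O(1)}M\big(M'M+M'^2M/Z+M'^2M^{1-\delta}\big)\ll(\log Q)^{O(1)}Q^2/Z.$$
This proves (5.1). ∎

By a diagonal argument, Lemma 4 remains true for some function $\eta=\eta(X)\to0$ with $\eta\ge1/L$. We fix such a function from now on.

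### 5.2. Equidistribution of a model measure

In this subsection and the next we assume that $H\ge L$. Choose powers of two $P_1,P_2,Q_1,Q_2$ such that $[P_1,P_2]$ and $[Q_1,Q_2]$ are as large as possible subject to
$$[P_1,P_2]\subset\big[\exp(L^{3/2}\ell^{1/3}),\,\exp(L^{3/2}\ell^{1/2})\big],\qquad [Q_1,Q_2]\subset[X^\eta,X^{1/5}].$$
Let $\mathcal P$ be the set of primes $p\in(P_1,P_2]$ with $\Omega(p-1)\le L^{1/4}$. Let $\mathcal Q$ be the set of all primes in $(Q_1,Q_2]$. These sets are disjoint. Put
$$\mathcal L=\sum_{p\in\mathcal P}\frac1{p-1},\qquad \mathcal M=\sum_{q\in\mathcal Q}\frac1{q-1}.$$
By (2.1), $\sum_{p\le P_2}\Omega(p-1)/p\ll\ell^2$. So the restriction on $\Omega(p-1)$ removes only $o(1)$ from $\mathcal L$, and both $\mathcal L$ and $\mathcal M$ tend to infinity.

Our model measure is
$$\lambda=\frac1{\mathcal L\mathcal M}\sum_{p\in\mathcal P}\sum_{q\in\mathcal Q}\sum_ua(u)\,\delta_{(p-1)(q-1)u}.$$
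Let $\theta=H/(XL)$. For a measure $\mu$ on $(0,\infty)$, set
$$D_\mu(z)=\frac1\theta\int_{(z,ze^\theta]}\frac{d\mu(v)}v .$$

**Proposition 3.** *We have $\displaystyle\int_X^{3X}|D_\lambda(z)-c\,\Phi(\tau)|\,dz=o(X)$.*

*Proof. Step 1: the main term.* Define $\lambda^0$ in the same way as $\lambda$, but with $q-1$ replaced by a variable $y\in(Q_1,Q_2]$ carrying the measure $dy/\log y$. Writing $z_p=z/(p-1)$, the density of $\lambda^0$ at $z\in[X,4X]$ is
$$\frac1{\mathcal L\mathcal M}\sum_{p\in\mathcal P}\frac1{p-1}\sum_{z_p/Q_2\le u<z_p/Q_1}\frac{a(u)}{u\log(z_p/u)}.$$
By (4.6) and partial summation, the inner sum is $(c\,\Phi(\tau)+o(1))\mathcal M$. Hence $D_{\lambda^0}=c\,\Phi(\tau)+o(1)$ uniformly on $[X,3X]$.

*Step 2: reduction to a mean square.* Split the ranges of $p$ and of $q$ or $y$ into dyadic intervals $(P,2P]$ and $(Q,2Q]$. There are at most $e^{2L}$ pairs $(P,Q)$. For each pair we use the notation of Section 4.3. Only $u\in(U/4,4U]$ affect $D_\lambda$ and $D_{\lambda^0}$ on $[X,3X]$. Put
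$$\alpha(t)=\sum_{p\in\mathcal P\cap(P,2P]}(p-1)^{-1-it},\qquad \gamma(t)=\sum_{U/4<u\le4U}a(u)u^{-1-it},\qquad \mathcal K(t)=\Big(\frac{\sin(\theta t/2)}{\theta t/2}\Big)^2 .$$
Then $|\alpha|\le\alpha(0)\le1$, $\gamma\ll1$ and $\beta^0(t)\ll1/(1+|t|)$.

For a finite signed measure $\mu$ of compact support in $(0,\infty)$, Plancherel's theorem in the variable $\log z$ gives
$$\int_0^\infty D_\mu(z)^2\,\frac{dz}z=\frac1{2\pi}\int_{\mathbb R}\Big|\int v^{-1-it}d\mu(v)\Big|^2\mathcal K(t)\,dt .\tag{5.3}$$
It therefore suffices to prove, for each pair $(P,Q)$, that
$$\int_{\mathbb R}|\alpha|^2\,|\beta-\beta^0|^2\,|\gamma|^2\,\mathcal K\,dt\ll e^{-\Delta}.\tag{5.4}$$
Indeed, Cauchy–Schwarz then yields $\int_X^{3X}|D_\lambda-D_{\lambda^0}|\ll Xe^{2L-\Delta/2}=o(X)$.

*Step 3: ordinary frequencies.* We have $\beta\gamma=\sum b(v)v^{-1-it}$, and
$$\frac R{\theta V}=LPe^{-\Delta'}\le e^{-\Delta'/2}.\tag{5.5}$$
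Expand the left side of (5.3) for $\mu=\sum b(v)\delta_v$. Proposition 2 with $h=8\theta V$, together with (5.5), gives
$$\int_{\mathbb R}|\beta\gamma|^2\mathcal K\,dt\ll\frac1{\theta V^2}\sum_{|v-v'|\le8\theta V}b(v)b(v')\le e^{O(\Delta)}.$$
Also $\int_{\mathbb R}|\beta^0\gamma|^2\ll1$. So the $t$ with $|\alpha(t)|\le P^{-1/20}$ contribute at most $P^{-1/10}e^{O(\Delta)}$ to (5.4). This is at most $e^{-\Delta}$, because $\log P\ge\ell^{1/12}\Delta$.

For $|t|>X$ we use $\mathcal K(t)\le4/(\theta t)^2$ and apply (2.4) on dyadic ranges. Since $\theta X\ge1$, Proposition 2 and (5.5) bound the contribution of this range by
$$\ll\frac1{\theta^2XV^2}\sum_vb(v)^2+\frac1X\ll e^{O(\Delta)-\Delta'/2}\le e^{-\Delta}.$$

*Step 4: exceptional frequencies.* It remains to consider
$$\mathcal T=\{t:|t|\le X,\ |\alpha(t)|>P^{-1/20}\}.$$
Let $\mathcal S\subset\mathcal T$ be $1$-separated, and put $k=\lceil\log X/\log P\rceil$. Then $k\ll L^{-3/2}\log X$ and $X\le P^k\le XP$.

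Write $\alpha(t)^k=\sum f(v)v^{-1-it}$, where $P^k\le v\le(2P)^k$. If $f(v)\neq0$, then $\Omega(v)\le kL^{1/4}$ by the definition of $\mathcal P$. Hence
$$f(v)\le k^{\Omega(v)}\le\exp(kL^{5/4})=X^{o(1)}.$$
Since $\sum f(v)/v\le1$, it follows that $\sum f(v)^2/v^2\le X^{o(1)}P^{-k}$. The first bound in (2.5) now gives $|\mathcal S|P^{-k/10}\le X^{o(1)}$, so that $|\mathcal S|\le X^{1/10+o(1)}$.

In particular $|\mathcal S|\sqrt X\le U$. The second bound in (2.5), with (3.3), yields
$$\int_{\mathcal T}|\gamma|^2\,dt\ll\sup_{\mathcal S}\sum_{t\in\mathcal S}|\gamma(t)|^2\ll U\log X\sum_{U/4<u\le4U}\frac{a(u)^2}{u^2}\ll\log X\,\max_ua(u)\le e^{L^3}.$$
By Lemma 4, the contribution of $\mathcal T$ to (5.4) is $O\big(\exp(L^3-2(\log X)^{1/6})\big)$. This completes the proof. ∎

### 5.3. The lower bound

We now prove that
$$\int_X^{2X}\big(c\,\Phi(\tau)H-N(x,H)\big)_+\,dx=o(XH).\tag{5.6}$$
If $H<L$, this is trivial, because $\Phi(\tau)=o(1)$. So assume that $H\ge L$.

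We first compare $\lambda$ with the true counting measure. Put
$$W(m)=\frac{\#\{p\in\mathcal P:p\mid m\}\cdot\#\{q\in\mathcal Q:q\mid m\}}{\mathcal L\mathcal M}.$$
Since $\mathcal L,\mathcal M\to\infty$, inequality (2.2) shows that $W(m)=1+o(1)$ outside a set with $o(Y)$ elements up to $Y$, for $Y\asymp X$. By Lemma 2 with $\xi=0$,
$$\sum_{\varphi(m)\le3X}(1-W(m))_+=o(X).$$
On the other hand, $\varphi(pqn)\ge(p-1)(q-1)\varphi(n)$, so (1.1) gives $\sum_{\varphi(m)\le3X}W(m)\le(c+o(1))3X$. Using (1.1) once more, we conclude that
$$\sum_{\varphi(m)\le3X}(W(m)-1)_+=o(X).\tag{5.7}$$

The measure $\lambda$ places a mass $1/(\mathcal L\mathcal M)$ at $(p-1)(q-1)\varphi(n)$ for each triple $(p,q,n)$ in a certain set. We consider the part of it in $(0,3X]$.

If $p\mid n$, then $\varphi(n/p)\le\varphi(n)/(p-1)$. By (1.1), there are $O(X/(p^2q))$ such $n$ for given $p$ and $q$. The case $q\mid n$ is similar. These triples carry total mass $O(X/P_1)=o(X)$.

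For every other triple, $(p-1)(q-1)\varphi(n)=\varphi(pqn)$, and the triples with $pqn=m$ carry mass at most $W(m)$. By (5.7), there is thus a positive measure $\lambda'$ of total mass $o(X)$ such that
$$N(x,H)\ge\lambda((x,x+H])-\lambda'((x,x+H])\qquad(X\le x\le2X).$$

Let $H'=(1-4/L)H$, so that $(x+H')e^\theta\le x+H$. A point $v$ contributes to $D_\lambda(z)$ only for $z\in[ve^{-\theta},v)$, an interval of length at most $\theta v$. Therefore
$$\lambda((x,x+H])\ge\int_x^{x+H'}D_\lambda(z)\,dz\ge c\,\Phi(\tau)H'-\int_x^{x+H'}|D_\lambda(z)-c\,\Phi(\tau)|\,dz .$$
Integrating over $x\in[X,2X]$ and applying Proposition 3 proves (5.6).

### 5.4. The upper bound and the proof of Theorem 1

Let $\mathcal E$ be the set of integers $v\le3X$ with $\rho(v)>He^{\Delta'}$. By (3.2),
$$|\mathcal E|\le\frac{3X}{He^{\Delta'}}\sum_{v\le3X}\frac{\rho(v)}v\le\frac{3X}He^{\Delta-\Delta'}.$$
The set $\mathcal X$ of $x\in[X,2X]$ for which $(x,x+H]$ meets $\mathcal E$ therefore has measure at most $H|\mathcal E|=o(X)$.

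Let $M(Y)$ be the number of $m$ with $\varphi(m)\le Y$ and $\rho(\varphi(m))\le He^{\Delta'}$. Put $N_-(x)=M(x+H)-M(x)$. Then $N_-\ge0$, and $N_-(x)=N(x,H)$ for $x\notin\mathcal X$. So (5.6) holds with $N_-(x)$ in place of $N(x,H)$. By Lemma 3,
$$\int_X^{2X}N_-(x)\,dx=\int_0^H\big(M(2X+s)-M(X+s)\big)\,ds=(c\,\Phi(\tau)+o(1))XH .$$
These two facts together give
$$\int_X^{2X}\big|N_-(x)-c\,\Phi(\tau)H\big|\,dx=o(XH).$$
Since $N(x,H)=N_-(x)$ outside $\mathcal X$, Theorem 1 follows from Markov's inequality. ∎
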